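\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Classification of CMC trinoids]{Classification of CMC trinoids and isospectral CMC surfaces with Delaunay ends}
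\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all immersed CMC surfaces of genus zero with three Delaunay ends, including nodoid ends and multiply covered ends. We determine which ends occur, and show that the trinoids with given ends are exactly the iterated B\"acklund transforms of one trinoid built from the hypergeometric equation. They are parametrised by an explicit restricted product of trees. The proof rests on a result for every genus: on a Riemann surface of negative Euler characteristic, the holonomy of the associated family determines a CMC surface with Delaunay ends up to finitely many B\"acklund transforms.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we classify \emph{trinoids}, that is, immersed surfaces in $\R^3$ of constant mean curvature (CMC) one which have genus zero and three ends asymptotic to Delaunay surfaces. An end has \emph{type} $(m,r)$ if it is asymptotic to the $m$--fold cover of the Delaunay surface with necksize $r\le\frac12$, $r\neq0$. Here $r=\frac12$ is the round cylinder, and the other positive and the negative values belong to unduloids and nodoids respectively. We make no assumption of embeddedness or symmetry.

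Korevaar, Kusner and Solomon \cite{kks} proved that a properly embedded annular CMC end is asymptotic to an unduloid or a cylinder. The first trinoids are due to Kapouleas \cite{kap}. The Alexandrov embedded ones, the \emph{triunduloids}, were classified by Gro\ss e-Brauckmann, Kusner and Sullivan \cite{gks}: there are at most two with given necksizes. Their proof starts from a mirror plane provided by Alexandrov reflection, and does not apply to immersed surfaces.

Immersed examples come from integrable systems. Schmitt \cite{schmitt}, Schmitt, Kilian, Kobayashi and Rossman \cite{skkr}, and Dorfmeister and Wu \cite{dw} constructed trinoids from Fuchsian equations by the loop group method of \cite{dpw}. Further surfaces arise from B\"acklund or Darboux transforms which close up at special spectral parameters. For Delaunay surfaces these are the \emph{bubbletons} \cite{sw,kob}. Cho, Leschke and Ogata \cite{clo} parametrised them explicitly and found new ones on multiple covers. Kilian, Schmitt and Sterling \cite{kss} showed that bubbles can be added to trinoids as well, see also \cite{dk}. These constructions start from chosen data, and leave open whether they produce every trinoid. The classification of CMC trinoids is one of the open problems listed in \cite[Section 6]{schmitt}, and we solve it here.

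We begin with a single end (Section~\ref{sec:ends}). Kilian, Rossman and Schmitt \cite{krs} proved that a holomorphic perturbation of a Delaunay potential generates a Delaunay end. For a classification one needs the converse. We show that an end is a Delaunay end if and only if, for small spectral parameter, its associated family of flat connections has a regular singularity with the Delaunay exponents (Theorem~\ref{thm:ends}). As in Simpson's work on harmonic bundles \cite{simpson}, the bundle is extended over the puncture by a growth condition.

This lets us treat a surface with Delaunay ends like a compact one (Section~\ref{sec:iso}). Heller \cite{heller} showed that the isospectral deformations of a compact minimal surface of higher genus in $S^3$ are generated by simple factor dressing. We prove the corresponding statement for CMC surfaces in $\R^3$ with Delaunay ends and negative Euler characteristic. We also describe the isospectral set completely: it is a restricted product of trees, one for each spectral parameter, and the edges are the B\"acklund transforms (Theorem~\ref{thm:iso}).

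For a trinoid the traces of the holonomy are determined by the ends (Section~\ref{sec:trinoids}). We find that ends of types $(m_j,r_j)$ occur if and only if $m_1+m_2+m_3$ is odd and an explicit entire function $\cD$ is non--negative on $[0,1]$ (Theorem~\ref{thm:exist}). The remaining zeros of $\cD$ are the places where bubbles can be added or removed. We compute the tree at each of them, and so obtain the list of all trinoids (Theorem~\ref{thm:class}).

Finally, we specialise to simply covered ends (Section~\ref{sec:simple}). Here the inequalities under which trinoids were constructed in \cite{schmitt,skkr} turn out to be necessary for every trinoid. Each trinoid with embedded ends is an iterated B\"acklund transform of a triunduloid. For generic necksizes all of these have a mirror plane, although Alexandrov reflection is not available, and we determine exactly the necksizes for which the symmetry can be broken (Theorem~\ref{thm:mirror}).

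\section{Background}
\label{sec:background}

We collect the facts about flat connections and loop groups that we need. For details see \cite{bob,dpw,skkr,bdlq}. We write $\C_*=\C\setminus\{0\}$ and $\D_*=\{0<|\lambda|<1\}$.

\subsection{CMC surfaces and flat connections}

We identify $\R^3$ with $\mathfrak{su}(2)$, where $|X|^2=\det X$. A \emph{CMC surface} is a conformal immersion $f:M\to\R^3$ of a connected Riemann surface with mean curvature one with respect to its oriented normal. Two CMC surfaces on $M$ are \emph{congruent} if they differ by an orientation preserving rigid motion.

A \emph{CMC family} is a family of flat connections
\[
d_\lambda=\nabla+\lambda^{-1}\Phi-\lambda\Phi^*,\qquad\lambda\in\C_*,
\]
on $M\times\C^2$, where $\nabla$ is special unitary and $\Phi$ is a nilpotent, nowhere vanishing $(1,0)$--form. It is unitary for $|\lambda|=1$. The \emph{associated family} of a CMC surface $f$ is the CMC family
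\begin{equation}\label{eq:family}
d_\lambda=d+\tfrac i2(1-\lambda^{-1})\,\partial f-\tfrac i2(1-\lambda)\,\bar\partial f .
\end{equation}
It is the family of \cite{clo} with $\lambda$ replaced by $\lambda^{-1}$. Conversely, suppose that all holonomies of a CMC family are $I+O((\lambda-1)^2)$. Then $d_1=d$ after a unitary gauge, and $df=2i(\Phi+\Phi^*)$ defines a CMC surface with this associated family.

For a local coordinate $z$ there is a special unitary frame, unique up to sign, in which $d_\lambda=d+U\,dz+V\,d\bar z$ with
\begin{equation}\label{eq:lax}
U=\begin{pmatrix}\frac12u_z&\lambda^{-1}e^{u}\\ Qe^{-u}&-\frac12u_z\end{pmatrix},\qquad
V=\begin{pmatrix}-\frac12u_{\bar z}&-\bar Qe^{-u}\\ -\lambda e^{u}&\frac12u_{\bar z}\end{pmatrix}.
\end{equation}
We call it the \emph{adapted frame}. The metric of $f$ is $4e^{2u}|dz|^2$, and $Q\,dz^2$ is a fixed multiple of the Hopf differential. Flatness says that $Q$ is holomorphic and that the Gauss equation
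\begin{equation}\label{eq:gauss}
u_{z\bar z}+e^{2u}-|Q|^2e^{-2u}=0
\end{equation}
holds. Tensoring a CMC family with a flat line bundle with holonomy $\pm1$ does not change the surface. When we work on a single end, we use this to treat frames which change sign around the end as single valued.

\subsection{B\"acklund transforms}\label{sec:bt}

Let $\mu\in\D_*$, and let $\ell$ be a $d_\mu$--parallel line subbundle defined on all of $M$. With $\pi$ denoting orthogonal projections, put
\[
R_\lambda=\beta(\lambda)\pi_\ell+\pi_{\ell^\perp},\qquad
\beta(\lambda)=\frac{(1-\bar\mu)(\lambda-\mu)}{(1-\mu)(1-\bar\mu\lambda)},\qquad
\hat d_\lambda=R_\lambda\circ d_\lambda\circ R_\lambda^{-1}.
\]
Since $\ell$ is parallel, $\hat d_\lambda$ has no pole at $\mu$. Since $R_\lambda$ is unitary on the unit circle, it has no pole at $1/\bar\mu$ either. As $R_0$ is invertible, $\hat d_\lambda$ is a CMC family. We call it the \emph{B\"acklund transform} with parameter $\mu$ along $\ell$. If $d_\lambda$ is the associated family of $f$, then differentiation at $\lambda=1$ shows that $\hat d_\lambda$ is the associated family of
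\begin{equation}\label{eq:bt}
\hat f=f+\frac{1-|\mu|^2}{|1-\mu|^2}\;i(\pi_\ell-\pi_{\ell^\perp}):M\to\R^3 .
\end{equation}
The image $\ell^\perp$ of $R_\mu$ is $\hat d_\mu$--parallel, and the B\"acklund transform along it returns $d_\lambda$.

This is the simple factor dressing of \cite{tu,kss}. Up to passing to parallel surfaces it is the $\mu$--Darboux transformation used in \cite{clo}, see \cite{bdlq}. We use the form \eqref{eq:bt} because $\hat f$ is immersed at the umbilics of $f$ too.

\subsection{Loop groups}\label{sec:dpw}

Fix $0<\rho<1$, and consider \emph{loops}, that is, $\SL$--valued maps holomorphic near the circle $|\lambda|=\rho$. A loop $F$ is \emph{unitary} if it extends holomorphically to $\rho\le|\lambda|\le1/\rho$ and is unitary on the unit circle. A loop $B$ is \emph{positive} if it extends holomorphically to $|\lambda|\le\rho$, and $B(0)$ is upper triangular with positive diagonal. By the Iwasawa decomposition \cite{mcintosh}, every loop is uniquely a product $B^{-1}F$ of a positive and a unitary loop. The factors depend smoothly on the loop in the Wiener norm on $|\lambda|=\rho$.

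We use the following form of the construction of \cite{dpw}. Let $\xi$ be a holomorphic $\mathfrak{sl}(2,\C)$--valued $1$--form on $M$ such that $\lambda\xi$ is holomorphic for $|\lambda|\le\rho$, and is nilpotent and nowhere zero at $\lambda=0$. Let $\Psi$ be a parallel frame of $d+\xi$ on the universal cover whose monodromies $\Psi^{-1}\gamma^*\Psi$ are unitary loops, and write $\Psi=B^{-1}F$. Then $B$ is defined on $M$, and
\begin{equation}\label{eq:dpw}
B\circ(d+\xi)\circ B^{-1}=d-dF\,F^{-1}
\end{equation}
is a CMC family on $M$ with the same monodromies.

\subsection{Delaunay surfaces}\label{sec:del}

A \emph{Delaunay cylinder of type} $(m,r)$ is the $m$--fold cover of a Delaunay surface with necksize $r$, parametrised conformally by $\zeta=x+iy\in\C/2\pi i\Z$ so that the curves $x=\mathrm{const}$ are its circles. Its \emph{weight} is $w=4r(1-r)\le1$. In the adapted frame its family, the \emph{Delaunay family}, is
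\[
d^0_\lambda=d+X\,dx+iY\,dy,\qquad X=U+V,\quad Y=U-V .
\]
The function $u=u(x)$ is periodic, $2e^u$ oscillates between $m|r|$ and $m(1-r)$, and $Q=m^2w/16$. The endomorphism $Y$ is parallel, and $Y^2=\nu^2I$ with
\begin{equation}\label{eq:nu}
\nu^2=\tfrac14u_x^2+e^{2u}+|Q|^2e^{-2u}+Q\lambda^{-1}+\bar Q\lambda .
\end{equation}
Inserting the values above, we recover the exponents of \cite{clo}:
\begin{equation}\label{eq:t}
\nu=\frac{mt}2,\qquad t=\sqrt{1-ws},\qquad s=-\frac{(\lambda-1)^2}{4\lambda}.
\end{equation}
The function $s$ maps the unit circle onto $[0,1]$, and $\D_*$ biholomorphically onto $\C\setminus[0,1]$. We also put
\begin{equation}\label{eq:c}
\theta=\pi m(1-t),\qquad c=\cos\theta=(-1)^m\cos2\pi\nu .
\end{equation}
Then $c$ is an entire function of $s$. It determines the type, because $(dc/ds)^2/(1-c^2)=\pi^2m^2w^2/(4(1-ws))$.

\begin{rem}\label{rem:rot}
Suppose that a CMC family has $y$--independent coefficients in some unitary frame, and that its $dy$--coefficient has eigenvalues $\pm i\nu$. Then a $y$--independent gauge puts it in the form \eqref{eq:lax}, and \eqref{eq:nu} determines $Q$ and the energy of the solution $u(x)$ of \eqref{eq:gauss}. Hence it is the Delaunay family of type $(m,r)$, up to a translation in $x$.
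\end{rem}

\begin{lemma}\label{lem:hyp}
Let $\mu\in\D_*$ with $\nu(\mu)^2>0$. Then the $d^0_\mu$--parallel sections of one eigenline of $Y$ decay exponentially in $x$, and those of the other grow exponentially.
\end{lemma}

\begin{proof}
The set $\Omega=\{\lambda\in\D_*\mid\nu^2\notin(-\infty,0]\}$ is the unit disc slit along a real segment starting at $0$. Choose $\Re\nu>0$ on $\Omega$, and let $T$ be a period of $u$. A parallel section $\sigma$ with $Y\sigma=\nu\sigma$ satisfies $|\sigma(x+T)|=e^{-\kappa T}|\sigma(x)|$, where $\kappa$ is harmonic on $\Omega$. The other eigenline has the exponent $-\kappa$.

On the unit circle the connection is unitary. In the interior of the slit, $X$ and $Y$ are real and the two eigenlines are complex conjugate. In both cases the two multipliers have modulus one, and by continuity $\kappa$ tends to zero at every point of $\partial\Omega\setminus\{0\}$. Moreover $\sigma_x=-\nu\sigma-2V\sigma$ with $V$ bounded, so that $\kappa=\Re\nu+O(1)$. Thus $\kappa$ is bounded below and not constant. The maximum principle, with one exceptional boundary point, gives $\kappa>0$.
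\end{proof}

\section{Delaunay ends and regular singularities}
\label{sec:ends}

We use a weak notion of convergence, which requires no rate.

\begin{definition}
An end of a CMC surface $f$ is a \emph{Delaunay end of type} $(m,r)$ if it has a parametrisation $\psi$ by the half cylinder $x\ge0$ such that $f\circ\psi-f_0\to0$ in $C^2$ as $x\to\infty$, for a Delaunay cylinder $f_0$ of type $(m,r)$. A CMC surface \emph{has Delaunay ends} if it is the union of a compact set and finitely many Delaunay ends.
\end{definition}

We compare this with two properties of a CMC family on a half cylinder. From now on $z=e^{-\zeta}$ on an end, and half cylinders may be shortened without mention.

\begin{definition}
The family is \emph{Fuchsian} of type $(m,r)$ if there is an $\SL$--valued gauge $B$, holomorphic in $\lambda$ near $0$, such that
\[
B^{-1}\circ d_\lambda\circ B=d+A(z,\lambda)\,d\zeta,
\]
where $\lambda A$ is holomorphic near $(z,\lambda)=(0,0)$ and $A_0=A(0,\cdot)$ has eigenvalues $\pm\nu$.

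It is \emph{exponentially Delaunay} of type $(m,r)$ if, in some unitary frame, its coefficients differ from those of a Delaunay family of this type by terms which are $O(e^{-\varepsilon x})$ together with all derivatives, for some $\varepsilon>0$.
\end{definition}

The Fuchsian property does not depend on the holomorphic coordinate at $z=0$. By the method of Frobenius, wherever $2\nu(\lambda)\notin\Z$ there is a gauge $P=I+O(z)$, holomorphic in $z$ and $\lambda$, with
\begin{equation}\label{eq:frob}
(BP)^{-1}\circ d_\lambda\circ BP=d+A_0\,d\zeta .
\end{equation}

\begin{prop}\label{prop:fuchs}
A Delaunay end of type $(m,r)$ has a conformal coordinate $\zeta$ on a half cylinder in which $u$ is bounded. Around the end, the adapted frame changes by the sign $(-1)^m$, and the holonomy of \eqref{eq:family} has trace $2c$. The family is Fuchsian of type $(m,r)$, with $|B|=O(e^{x/5})$.
\end{prop}

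\begin{proof}
Let $Q_0=m^2w/16$. Far out on the end, $C^2$--convergence lets us write the quadratic differential of \eqref{eq:lax} as $Q_0\eta^2$, where $\eta$ is a holomorphic $1$--form with $\psi^*\eta-(dx+i\,dy)\to0$. Being closed, $\eta$ has period $2\pi i$. Thus $\zeta=\int\eta$ maps into $\C/2\pi i\Z$, and the differential of $\zeta\circ\psi$ tends to the identity. So $\zeta$ is a conformal coordinate on a smaller end, and its image contains a half cylinder.

In this coordinate $Q=Q_0$. The function $|Q|e^{-2u}$ is half the difference of the principal curvatures, so $u$ is bounded. By \eqref{eq:gauss} its derivatives are bounded as well, and its translates towards infinity subconverge smoothly to translates of the Delaunay solution. The trace of the holonomy of \eqref{eq:lax} is the same on all circles, and hence equals $2\cos2\pi\nu$. Comparing with $d_1=d$, we obtain the sign of the frame and the trace $2c$.

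We now solve $B_{\bar\zeta}+VB=0$. For small $\epsilon>0$ put $B=\diag(h,h^{-1})\hat B$ with $h^2=e^u/\epsilon$. The equation becomes
\begin{equation}\label{eq:W}
\hat B_{\bar\zeta}=W\hat B,\qquad
W=\begin{pmatrix}0&\epsilon\bar Qe^{-2u}\\ \epsilon^{-1}\lambda e^{2u}&0\end{pmatrix},
\end{equation}
and $W=O(\epsilon)$ uniformly for $|\lambda|\le\epsilon^2$. We may assume that the end is $0<|z|\le1$. The operator
\[
\mathcal C\phi(z)=\frac1\pi\int_{|p|<1}\frac{\phi(p)}{\bar p\,(p-z)}\,d^2p
\]
is a right inverse of $\partial_{\bar\zeta}=-\bar z\partial_{\bar z}$. It is bounded for the norm $\sup|z|^{1/5}|\phi|$, since $\int_\C|p|^{-6/5}|p-z|^{-1}d^2p=\mathrm{const}\,|z|^{-1/5}$. For small $\epsilon$ the Neumann series therefore solves $\hat B=I+\mathcal C(W\hat B)$. The solution is holomorphic in $\lambda$, and $\hat B-I=O(\epsilon|z|^{-1/5})$. By elliptic regularity it is smooth, and $\hat B_\zeta=O(|z|^{-1/5})$.

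As $W$ is trace free, $\det\hat B$ is holomorphic, and $\det\hat B-1=O(\epsilon|z|^{-2/5})$. So it extends to $z=0$, and by the maximum principle it is uniformly close to $1$. Dividing by its square root we achieve $\det B=1$.

By flatness $A=B^{-1}(UB+B_\zeta)$ is holomorphic. Since $\lambda A=O(|z|^{-2/5})$, it extends to $z=0$. Let $\pm\nu'$ be the eigenvalues of $A_0$. Comparing holonomies gives $\cos2\pi\nu'=\cos2\pi\nu$, and so $\nu'^2=(\nu+k)^2$ on an open set, for an integer $k$. Both $\nu'^2$ and $\nu^2$ are meromorphic at $\lambda=0$. But $\nu$ is not, because $\nu^2$ has a simple pole there. Hence $k=0$.
\end{proof}

For the converse we need to control B\"acklund transforms at the resonance points of the end.

\begin{lemma}\label{lem:res}
Let $\mu\in\D_*$ with $2\nu(\mu)\in\Z\setminus\{0\}$. Every B\"acklund transform with parameter $\mu$ of an exponentially Delaunay family is exponentially Delaunay of the same type.
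\end{lemma}

\begin{proof}
Let $\ell$ be the parallel line bundle. Along $y=0$, the equation for parallel sections is an exponentially small perturbation of a periodic system, which is hyperbolic by Lemma~\ref{lem:hyp}. By Floquet's and Levinson's theorems \cite[Chapter 3]{cl}, $\ell$ converges exponentially along this ray to an eigenline $\ell_0$ of $Y$. Transporting around the circles and differentiating the equation, we see that $\pi_\ell-\pi_{\ell_0}$ decays exponentially with all derivatives.

So $\hat d_\lambda$ is exponentially close to the B\"acklund transform of $d^0_\lambda$ along $\ell_0$. The latter has periodic, $y$--independent coefficients, and its $dy$--coefficient is conjugate to $iY$. By Remark~\ref{rem:rot} it is a Delaunay family of the same type, after a unitary gauge. This gauge has bounded derivatives, because both connection forms do.
\end{proof}

The implication (ii)$\Rightarrow$(i) below is a version of the theorem of \cite{krs}, and its proof uses their comparison of Iwasawa decompositions. We include it because we need it for all types $(m,r)$.

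\begin{theorem}\label{thm:ends}
For a CMC surface on a punctured disc and a type $(m,r)$, the following are equivalent:
\begin{enumerate}
\item[(i)] the puncture is a Delaunay end;
\item[(ii)] the associated family is Fuchsian;
\item[(iii)] the associated family is exponentially Delaunay.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:fuchs} shows that (i) implies (ii).

Assume (iii). The parallel frames of $d_1$ and $d_1^0$ are unitary, so their quotient has exponentially small derivative and converges exponentially. After a rotation, $df-df_0$ therefore decays exponentially with all derivatives. After a translation so does $f-f_0$, which gives (i).

It remains to show that (ii) implies (iii). By \eqref{eq:W}, for all sufficiently small $\rho$ the $y$--independent solutions of $\sigma_{\bar\zeta}+V\sigma=0$ for a Delaunay family of type $(m,r)$ grow at most like $e^{x/5}$, uniformly for $|\lambda|\le2\rho$. Fix such a $\rho$ for which $B$ is defined on $|\lambda|\le\rho$, and $2\nu\notin\Z$ on $|\lambda|=\rho$.

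{\bf Removing bubbles.} By \eqref{eq:frob}, $\Xi=BPA_0(BP)^{-1}$ is $d_\lambda$--parallel for $|\lambda|=\rho$, and the holonomy around the end is $H=e^{-2\pi i\Xi}$. Therefore
\[
\Xi=\frac{i\nu}{\sin2\pi\nu}\,(H-\cos2\pi\nu)
\]
extends meromorphically to $\C_*$, with $\Xi^2=\nu^2I$. On the unit circle $\Xi$ is hermitian, hence bounded, and has no poles. The poles $\mu$ with $\rho<|\mu|<1$ are finite in number, are simple, and satisfy $2\nu(\mu)\in\Z\setminus\{0\}$.

The residue at such a pole is nilpotent and parallel. Let $\ell$ be its kernel. With respect to $\ell\oplus\ell^\perp$, only the upper right entry of $\Xi$ has a pole. The lower left entry then vanishes at $\mu$, because $\Xi^2$ is holomorphic. So $R\,\Xi R^{-1}$ is holomorphic at $\mu$, where $R$ is the gauge of the B\"acklund transform along $\ell$. The transformed family is Fuchsian, with the gauge $\beta^{-1/2}RB$ and the same $A$.

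After finitely many such steps, $\Xi$ is holomorphic for $\rho\le|\lambda|\le1/\rho$. The steps are reversed by B\"acklund transforms with the same parameters. By Lemma~\ref{lem:res} it thus suffices to prove (iii) when $\Xi$ has no poles in this annulus.

{\bf The limit surface.} Since $\nu^2$ has a simple pole, $\lambda A_0$ is nilpotent and non--zero at $\lambda=0$. After a constant conjugation it equals $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ there. After a unitary change of frame, $B$ is positive. Let $F$ be the parallel frame of $d_\lambda$ with $F(\zeta_0)=I$. It takes values in the unitary loops, and
\[
F=BP\Psi,\qquad\Psi=e^{-(\zeta-\zeta_0)A_0}\,(BP)(\zeta_0)^{-1}.
\]
We have $\Psi(\zeta+iy)=\Psi(\zeta)e^{-iy\Xi(\zeta_0)}$, and the last factor is a unitary loop. In the Iwasawa decomposition $\Psi=B_0^{-1}F_0$, the factor $B_0$ is therefore independent of $y$. By \eqref{eq:dpw} and Remark~\ref{rem:rot},
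\[
d^0_\lambda=B_0\circ(d+A_0\,d\zeta)\circ B_0^{-1}
\]
is a Delaunay family of type $(m,r)$. By our normalisation of $A_0$ and $B_0$, it is written in its adapted frame.

The columns of $B_0$ solve $\sigma_{\bar\zeta}+V\sigma=0$. By the choice of $\rho$, the maps $B_0^{\pm1}$ and their derivatives are $O(e^{x/5})$ near $|\lambda|=\rho$. As $P=I+O(e^{-x})$, we obtain
\[
(B_0B^{-1})(FF_0^{-1})=B_0PB_0^{-1}=I+O(e^{-x/2})
\]
with all derivatives. The left hand side is an Iwasawa decomposition. Hence $G=FF_0^{-1}$ is single valued and equals $I+O(e^{-x/2})$ with all derivatives. Since $d_\lambda=G\circ d^0_\lambda\circ G^{-1}$, this proves (iii).
\end{proof}

The gauge of a B\"acklund transform is holomorphic and invertible at $\lambda=0$, so it preserves (ii). This gives:

\begin{cor}\label{cor:bt}
Every B\"acklund transform of a CMC surface with Delaunay ends has Delaunay ends of the same types.
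\end{cor}

\section{Isospectral CMC surfaces}
\label{sec:iso}

By Proposition~\ref{prop:fuchs}, a CMC surface with Delaunay ends is defined on $M=\bar M\setminus D$, where $\bar M$ is a compact Riemann surface and $D$ is finite. In this section the genus is arbitrary, and we assume $\chi(M)<0$. We fix $p\in M$ and write $H_\gamma(\lambda)$ for the holonomy of \eqref{eq:family} along $\gamma\in\pi_1(M,p)$.

\begin{definition}
Two CMC surfaces $f,\tilde f:M\to\R^3$ with Delaunay ends are \emph{isospectral} if $\tr H_\gamma(\lambda)=\tr\tilde H_\gamma(\lambda)$ for all $\gamma$ and $\lambda$.
\end{definition}

Since $c$ determines the type, isospectral surfaces have ends of the same types. B\"acklund transforms are isospectral, and our aim is the converse. The strategy is that of \cite{heller} for compact surfaces.

\begin{prop}\label{prop:G}
Let $f$ and $\tilde f$ be isospectral. There is a holomorphic family $G_\lambda$, $\lambda\in\C_*$, of non--zero parallel homomorphisms from $d_\lambda$ to $\tilde d_\lambda$, and every meromorphic family of parallel homomorphisms is a scalar multiple of it. The map $G_\mu$ is invertible for all but finitely many $\mu\in\D_*$. If it is invertible for all $\mu\in\D_*$, then $f$ and $\tilde f$ are congruent.
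\end{prop}

\begin{proof}
Parallel homomorphisms correspond to solutions $C$ of the linear system $\tilde H_\gamma C=CH_\gamma$, whose coefficients are holomorphic on $\C_*$. Unitary representations with the same character are equivalent. So there is a non--zero solution for all $|\lambda|=1$, and by analyticity for all $\lambda$.

{\bf Extension over the ends.} Let $\mathbb B$ be a small disc about $\lambda=0$. The $(0,1)$--parts of $d_\lambda$ and $\tilde d_\lambda$ are holomorphic in $\lambda\in\mathbb B$, and make the bundle of homomorphisms into a holomorphic bundle on $M\times\mathbb B$. We extend it to a bundle $\mathcal H$ on $\bar M\times\mathbb B$ by using the trivialisation $G\mapsto\tilde B^{-1}GB$ at each end. Here $B$ and $\tilde B$ are the frames of Proposition~\ref{prop:fuchs}, and their signs $(-1)^m$ cancel.

Let $K$ be the canonical bundle of $\bar M$. The $(1,0)$--part of the induced connection, multiplied by $\lambda$, maps $\mathcal H$ to $\mathcal H\otimes K(D)$ and is linear over the holomorphic functions of $\lambda$. By Grauert's theorem \cite{gr} the direct images of these two bundles on $\mathbb B$ are coherent, and they commute with restriction to a generic $\lambda$. So the kernel $\mathcal N$ of the induced map is coherent. It is torsion free, hence locally free, and its generic fibre consists of the parallel homomorphisms which are holomorphic on $\bar M$.

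If $2\nu\notin\Z$ at every end, then all parallel homomorphisms are holomorphic on $\bar M$. Indeed, in the frames \eqref{eq:frob} such a homomorphism is $e^{-\zeta\tilde A_0}Ce^{\zeta A_0}$. It is single valued, and $e^{2\pi i\nu}\ne e^{-2\pi i\nu}$. So $C$ maps the eigenlines of $A_0$ to the corresponding eigenlines of $\tilde A_0$, and the homomorphism is constant in these frames. Thus the rank of $\mathcal N$ is the generic dimension of the space of parallel homomorphisms, and it is at least one.

{\bf The limit $\lambda=0$.} Let $G$ be a section of $\mathcal N$ near $0$ which is not divisible by $\lambda$. Then $G_0$ is a non--zero holomorphic section on $\bar M$ with $\tilde\Phi G_0=G_0\Phi$. In adapted frames this says
\[
G_0=\begin{pmatrix}a&b\\0&e^{u-\tilde u}a\end{pmatrix}.
\]
The function $\det G_0$ is holomorphic on $\bar M$, hence constant. Suppose that it is zero. Then $a=0$, and by \eqref{eq:lax} the holomorphicity of $G_0$ says that $be^{-(u+\tilde u)/2}$ is holomorphic. Therefore, in local coordinates $z$,
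\[
b^2e^{-u-\tilde u}\,\partial_z\otimes\partial_z
\]
defines a holomorphic section of $K^{-2}$ on $M$. At an end, its coefficient with respect to $\partial_\zeta\otimes\partial_\zeta$ is $O(|z|^{-4/5})$ by Proposition~\ref{prop:fuchs}, and so it extends holomorphically. We obtain a non--zero section of $K(D)^{-2}$, which has degree $2\chi(M)<0$. This is impossible, so $\det G_0\neq0$.

Thus $\det$ is a quadratic form without non--trivial zeros on the fibre of $\mathcal N$ at $0$. It follows that $\mathcal N$ has rank one, and that its generator is invertible for all small $\lambda$, including $\lambda=0$.

{\bf Conclusion.} The solutions of $\tilde H_\gamma C=CH_\gamma$ now form a locally free sheaf of rank one on $\C_*$. It is trivial, and a generator gives the family $G_\lambda$, which vanishes for no $\lambda$. Near $0$ it is a nowhere vanishing multiple of the generator of $\mathcal N$. So $\det G_\lambda$ has no zeros near $0$, and only finitely many in $\D_*$. Moreover, the class of $G_\lambda$ in $\mathrm{PGL}(2,\C)$ extends holomorphically to $\lambda=0$.

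Taking $\tilde f=f$, we see that the parallel endomorphisms of $d_\lambda$ are scalar for generic $\lambda$. Returning to arbitrary $\tilde f$, this shows that $G_\lambda^*G_\lambda$ is scalar on the unit circle, so that $G_\lambda$ is a non--zero multiple of a unitary map there.

Suppose that $G_\lambda$ is invertible on $\D_*$. At each point of $M$, the map $\lambda\mapsto\operatorname{Ad}G_\lambda\in\mathrm{SO}(3,\C)$ is then holomorphic on the closed unit disc and real on its boundary. Hence it is constant. Since $\det G_\lambda$ is constant on $M$, it follows that $G_1$ intertwines $d_\lambda$ and $\tilde d_\lambda$ for all $\lambda$. As $d_1=\tilde d_1=d$, the map $G_1$ is constant on $M$, and \eqref{eq:family} gives $d\tilde f=G_1\,df\,G_1^{-1}$.
\end{proof}

To record how $G_\lambda$ degenerates we use the Bruhat--Tits tree \cite[Chapter II]{serre}. For $\mu\in\D_*$ let $\cO_\mu$ be the ring of holomorphic germs at $\mu$, let $\mathcal K_\mu$ be its field of fractions, and put $\tau=\lambda-\mu$. A \emph{lattice} is a free $\cO_\mu$--submodule of $\mathcal K_\mu^2$ of rank two. Lattices up to scalar factors are the vertices of a tree. The neighbours of $\Lambda$ are the lattices strictly between $\Lambda$ and $\tau^{-1}\Lambda$, so they correspond to the lines in $\Lambda/\tau\Lambda\cong\C^2$.

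The lattices which are preserved by all holonomies $H_\gamma$ of $f$ form a subtree $\cT_\mu$, with base vertex $\cO_\mu^2$. It is a single vertex exactly when $d_\mu$ is irreducible. We write $\prod'_\mu\cT_\mu$ for the set of all choices of one vertex in each $\cT_\mu$, $\mu\in\D_*$, such that all but finitely many are base vertices.

\begin{theorem}\label{thm:iso}
Let $f:M\to\R^3$ be a CMC surface with Delaunay ends and $\chi(M)<0$. Then
\[
\tilde f\longmapsto\big(G(p)^{-1}\cO_\mu^2\big)_{\mu\in\D_*}
\]
is a bijection from the congruence classes of surfaces isospectral to $f$ onto $\prod'_\mu\cT_\mu$. The B\"acklund transforms of $\tilde f$ with parameter $\mu$ are obtained exactly by moving its vertex in $\cT_\mu$ along an edge. In particular, $\tilde f$ is isospectral to $f$ if and only if it is congruent to a surface obtained from $f$ by finitely many B\"acklund transforms.
\end{theorem}

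\begin{proof}
The lattice $G(p)^{-1}\cO_\mu^2$ is invariant, and its class is the base vertex if and only if $G_\mu$ is invertible. By Proposition~\ref{prop:G} the map is well defined.

Suppose that $f_1$ and $f_2$ have the same image, and let $G^1$ and $G^2$ be their families of homomorphisms. The family of Proposition~\ref{prop:G} for the pair $(f_1,f_2)$ is a scalar multiple of $G^2(G^1)^{-1}$, and so it is invertible at every $\mu\in\D_*$. Hence $f_1$ and $f_2$ are congruent.

By Corollary~\ref{cor:bt}, the B\"acklund transform of $\tilde f$ with parameter $\mu$ along $\ell$ is again isospectral to $f$. Its family of homomorphisms is a scalar multiple of $RG$. In the unit disc, $R$ is invertible except at $\mu$, where
\[
R(p)^{-1}\cO_\mu^2=\cO_\mu^2+\tau^{-1}\ell_p .
\]
So only the vertex at $\mu$ changes, and it moves to the neighbour given by $\ell_p$. A neighbour is invariant exactly when the corresponding line is invariant under all $\tilde H_\gamma(\mu)$, that is, when it extends to a parallel line bundle on $M$. This proves the statement about edges. Since each $\cT_\mu$ is connected, the map is surjective.
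\end{proof}

\section{All CMC trinoids}
\label{sec:trinoids}

We label the ends of a trinoid. It is then a CMC surface on $\Sigma=\C\setminus\{0,1\}$, with ends of types $(m_j,r_j)$ at $0$, $1$ and $\infty$. We write $w_j,t_j,\nu_j,\theta_j,c_j$ for the quantities of Section~\ref{sec:del}.

The holonomies around the ends satisfy $H_1H_2H_3=I$ and $\tr H_j=2c_j$. We recall three classical facts, see \cite{goldman}. These three traces determine all others. They determine an irreducible representation up to conjugation. The representation is reducible if and only if
\begin{equation}\label{eq:D}
\cD=1-c_1^2-c_2^2-c_3^2+2c_1c_2c_3=(1-c_1^2)(1-c_2^2)-(c_1c_2-c_3)^2
\end{equation}
vanishes. In particular, \emph{two trinoids are isospectral if and only if their ends have the same types}. We regard $\cD$ as an entire function of $s$, or as a function of $\lambda$.

\subsection{Existence}

There are two obstructions. First, for $|\lambda|=1$ we have $H_j=c_j+v_j$ with $v_j\in\mathfrak{su}(2)=\R^3$, and $\cD=|v_1\times v_2|^2$. So $\cD\ge0$ for $s\in[0,1]$.

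Second, the frame adapted to the global coordinate $z$ of $\Sigma$ changes by three signs around the ends, and their product is one. It differs from the frame adapted to the coordinate $\zeta$ of an end by a rotation through half the argument of $d\zeta/dz$, and this argument winds once around the end. By Proposition~\ref{prop:fuchs} the three signs are $(-1)^{m_j+1}$. So $m_1+m_2+m_3$ is odd.

Given this parity, \eqref{eq:D} shows that
\begin{equation}\label{eq:zeros}
\cD=0\quad\Longleftrightarrow\quad m_1t_1\pm m_2t_2\pm m_3t_3\ \text{ is an odd integer for some choice of signs.}
\end{equation}
Near $s=\infty$ these four sums are odd meromorphic functions of $\sqrt s$. None of them is a non--zero constant, so $\cD\not\equiv0$. At least one has a pole at $\infty$ and takes all large values. Hence $\cD$ has infinitely many zeros in $\D_*$, and they accumulate only at $\lambda=0$.

We now show that there are no further obstructions. For $m_j=1$ this construction goes back to \cite{schmitt,skkr,dw}.

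\begin{theorem}\label{thm:exist}
There is a trinoid with ends of types $(m_j,r_j)$, $j=1,2,3$, if and only if $m_1+m_2+m_3$ is odd and $\cD(s)\ge0$ for all $s\in[0,1]$.
\end{theorem}

\begin{proof}
Assume both conditions. On $\Sigma$ consider
\begin{equation}\label{eq:hyp}
\xi=\begin{pmatrix}0&\lambda^{-1}\\ \lambda q&0\end{pmatrix}dz,\qquad
q=\frac{q_1}{z^2}+\frac{q_2}{(z-1)^2}+\frac{q_3-q_1-q_2}{z(z-1)},\qquad q_j=\nu_j^2-\tfrac14 .
\end{equation}
The form $\lambda\xi$ is polynomial in $\lambda$, and parallel sections of $d+\xi$ correspond to solutions of the hypergeometric equation $\phi''=q\phi$. At $0$ and $\infty$, the gauge $\diag(z^{1/2},z^{-1/2})$ turns $\xi$ into
\[
\begin{pmatrix}\frac12&\lambda^{-1}\\ \lambda z^2q&-\frac12\end{pmatrix}\frac{dz}z ,
\]
whose residues have eigenvalues $\pm\nu_1$ and $\pm\nu_3$. The same applies at $1$, with $z-1$ in place of $z$. So the holonomies of $d+\xi$ have traces $-2\cos2\pi\nu_j$. Multiplying them by the signs $(-1)^{m_j+1}$, whose product is one, we obtain matrices $L_j(\lambda)$ with $L_1L_2L_3=I$ and $\tr L_j=2c_j$.

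Next we write down a unitary representation with these traces. If all $r_j$ were $\frac12$, then $\cD=-4$ at $s=1$. So we may assume $r_1\ne\frac12$, and then $\theta_1$ is real analytic on the unit circle. By \eqref{eq:D} and $\cD\ge0$, the function $h=(c_1c_2-c_3)/\sin\theta_1$ is bounded on the circle, hence real analytic, and $1-c_2^2-h^2\ge0$. A non--negative real analytic function on the circle has zeros of even order. So $1-c_2^2-h^2=|b|^2$ for a complex valued real analytic function $b$. Put
\[
S_1=\begin{pmatrix}e^{i\theta_1}&0\\0&e^{-i\theta_1}\end{pmatrix},\qquad
S_2=\begin{pmatrix}c_2+ih&b\\-\bar b&c_2-ih\end{pmatrix},\qquad S_3=(S_1S_2)^{-1}.
\]
Then $\tr S_j=2c_j$. Since $S_j$ is unitary with eigenvalues $e^{\pm i\theta_j}$, and $\theta_j=O((\lambda-1)^2)$, we have $S_j=I+O((\lambda-1)^2)$.

Choose $\rho$ so close to $1$ that the $S_j$ are unitary loops and $\cD\neq0$ for $\rho\le|\lambda|<1$. On a thin annulus about $|\lambda|=\rho$ both representations are irreducible, and the solutions of $L_jC=CS_j$ form a holomorphic line bundle. This bundle is trivial, so there is a holomorphic invertible solution $C$. Conjugating the $S_j$ by $\diag(\lambda^n,1)$ for a suitable $n$, we arrange that $\det C$ has winding number zero. We can then normalise $\det C=1$.

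The parallel frame of $d+\xi$ with $\Psi(p)=C$ has the unitary monodromies $(-1)^{m_j+1}S_j$. So \eqref{eq:dpw} gives a CMC family on $\Sigma$. After tensoring with the flat line bundle given by the signs, its holonomies are $I+O((\lambda-1)^2)$, and it defines a CMC surface on $\Sigma$. By construction the family is Fuchsian of type $(m_j,r_j)$ at the $j$--th puncture. By Theorem~\ref{thm:ends} the surface is a trinoid with the required ends.
\end{proof}

We call this surface the \emph{hypergeometric trinoid}. Its family is gauge equivalent to $d+\xi$, up to signs, on a disc which contains all zeros of $\cD$ in $\D_*$. So its trees $\cT_\mu$, with their base vertices, are those of the hypergeometric monodromy $L_j$.

\begin{rem}
All covering numbers with odd sum occur. Indeed $|\theta_j|=2\pi m_j|r_j|s\,(1+O(r_j))$ on $[0,1]$. So $\cD\ge0$ there if the numbers $m_j|r_j|$ are small multiples of the sides of a fixed non--degenerate triangle, see \eqref{eq:tri} below.
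\end{rem}

\subsection{The trees}

Let $\mu\in\D_*$ be a zero of $\cD$ of order $k$. Write $H_j=c_j+v_j$, so that
\[
v_j^2=c_j^2-1,\qquad\tfrac12\tr(v_1v_2)=c_3-c_1c_2 .
\]
Then $\cT_\mu$ consists of the lattices which $v_1$ and $v_2$ map into themselves. We may permute the ends cyclically.

We need one observation. Let $X_1,X_2\in\mathfrak{sl}(2,\mathcal K_\mu)$ with $X_1^2=1$ and $a=\frac12\tr(X_1X_2)\in\cO_\mu$. Suppose that the scalar $X_2^2-a^2$ vanishes to finite order $l\ge0$. \emph{Then the lattices preserved by $X_1$ and $X_2$ form a path with $l$ edges.} To see this, choose a basis in which
\[
X_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X_2=\begin{pmatrix}a&b\\b'&-a\end{pmatrix},\qquad bb'=X_2^2-a^2 .
\]
Up to scalars, the lattices preserved by $X_1$ are $\cO_\mu\oplus\tau^n\cO_\mu$, $n\in\Z$, and they form a line in the tree. Such a lattice is preserved by $X_2$ if and only if $-\ord b\le n\le\ord b'$.

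There are three cases.

{\bf Generic zeros.} Suppose that $m_1t_1(\mu)\notin\Z$. Then $c_1^2-1=\sigma_1^2$ for a unit $\sigma_1\in\cO_\mu$. Taking $X_1=v_1/\sigma_1$ and $X_2=v_2$, we get $X_2^2-a^2=\cD/\sigma_1^2$. So $\cT_\mu$ is a path with $k$ edges.

{\bf Branch points.} Suppose that all $m_jt_j(\mu)$ are integers and $t_1(\mu)=0$. Then $v_1^2$ has a simple zero. So $\cO_\mu[v_1]$ is a discrete valuation ring with uniformiser $v_1$, and $\mathcal K_\mu^2$ has dimension one over its field of fractions. The lattices preserved by $v_1$ are therefore $v_1^n\Lambda$, $n\in\Z$, for a single $\Lambda$, and they give two vertices. As $d_\mu$ is reducible, $\cT_\mu$ has at least two vertices. So it is a single edge.

{\bf Resonance points.} Suppose that all $m_jt_j(\mu)$ are non--zero integers. Then $c_j^2-1=\sigma_j^2$, where $\sigma_j$ has a simple zero. We have $c_j=\pm1+O(\tau^2)$, and $\cD(\mu)=0$ gives $c_3-c_1c_2=O(\tau^2)$. For $X_j=v_j/\sigma_j$ it follows that $a\in\cO_\mu$ and $X_2^2-a^2=\cD/(\sigma_1\sigma_2)^2$. Hence $k\ge4$, and the lines $\mathcal A_1$ and $\mathcal A_2$ of lattices preserved by $X_1$ and by $X_2$ meet in a path with $k-4$ edges.

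A lattice $\Lambda$ is preserved by $v_j$, or equivalently by $\tau X_j$, if and only if it has distance at most one from $\mathcal A_j$. Indeed, if $\tau X_j\Lambda\subset\Lambda$, then $\Lambda+X_j\Lambda$ belongs to $\mathcal A_j$ and lies between $\Lambda$ and $\tau^{-1}\Lambda$. Conversely, if $\tau\Lambda'\subset\Lambda\subset\Lambda'$ with $\Lambda'\in\mathcal A_j$, then $\tau X_j\Lambda\subset\tau\Lambda'\subset\Lambda$.

In a tree, the distance from a non--empty intersection of two subtrees is the larger of the distances from each. So $\cT_\mu$ consists of all vertices at distance at most one from the path $\mathcal A_1\cap\mathcal A_2$. At the vertices of this path the holonomy at $\mu$ is scalar.

Together with Theorems~\ref{thm:iso} and~\ref{thm:exist}, this completes the classification.

\begin{theorem}\label{thm:class}
Let $m_1+m_2+m_3$ be odd and $\cD\ge0$ on $[0,1]$. The trinoids with ends of types $(m_j,r_j)$ are, up to congruence, exactly the surfaces obtained from the hypergeometric trinoid by finitely many B\"acklund transforms. Their congruence classes correspond bijectively to the elements of
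\[
{\prod_{\mu}}'\,\cT_\mu ,
\]
where $\mu$ runs through the infinitely many solutions of \eqref{eq:zeros} in $\D_*$. If $\cD$ vanishes to order $k$ at $\mu$, then $\cT_\mu$ is
\begin{enumerate}
\item[(i)] a path with $k$ edges, if some $m_jt_j(\mu)$ is not an integer;
\item[(ii)] a single edge, if all $m_jt_j(\mu)$ are integers and one of them is zero;
\item[(iii)] a path with $k-4$ edges together with the $\C\mathbb P^1$ of all neighbours of each of its vertices, if all $m_jt_j(\mu)$ are non--zero integers.
\end{enumerate}
There are no other trinoids. In particular, the trinoids with these ends form a countably infinite set if case {\rm(iii)} does not occur, and an uncountable set if it does.
\end{theorem}

\begin{rem}
Take three ends of type $(1,r)$ with $0<r<\frac13$. Then $\cD=(1-c)^2(1+2c)$ with $c=-\cos\pi t$. There is a single edge at each of $t=\frac13,\frac53,\frac73,\frac{11}3,\dots$. At each of $t=3,5,7,\dots$ there is one vertex with its $\C\mathbb P^1$ of neighbours. So the trinoids with these embedded ends contain families parametrised by $(\C\mathbb P^1)^N$ for every $N$.
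\end{rem}

\section{Trinoids with simply covered ends}
\label{sec:simple}

For $m_1=m_2=m_3=1$ the condition $\cD\ge0$ reduces to finitely many inequalities. That they suffice for existence was shown in \cite{schmitt,skkr}. We include the short argument for this along with the proof of necessity.

\begin{theorem}\label{thm:simple}
A trinoid with ends of types $(1,r_j)$ exists if and only if
\begin{equation}\label{eq:ineq}
|r_1|+|r_2|+|r_3|\le1,\qquad|r_i|\le|r_j|+|r_k|,\qquad|w_i|\le|w_j|+|w_k|
\end{equation}
whenever $\{i,j,k\}=\{1,2,3\}$.
\end{theorem}

\begin{proof}
For $s\in[0,1]$ put
\[
\alpha_j=\frac{|\theta_j|}\pi=|1-t_j|=\frac{|w_j|s}{1+t_j}.
\]
This function increases from $0$ to $2|r_j|$. We have $\cD=(\cos(\theta_1-\theta_2)-c_3)(c_3-\cos(\theta_1+\theta_2))$. So as long as all $\alpha_j\le1$, the condition $\cD\ge0$ is equivalent to the spherical triangle inequalities
\begin{equation}\label{eq:tri}
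\alpha_1+\alpha_2+\alpha_3\le2,\qquad\alpha_i\le\alpha_j+\alpha_k .
\end{equation}

Assume that $\cD\ge0$ on $[0,1]$. Letting $s\to0$ in \eqref{eq:tri} gives the inequalities for the weights. For $r_j>0$ we always have $\alpha_j\le1$. Suppose that $\alpha_j$ reaches $1$ for a nodoid end, and that this happens first at $s_0$, for $j=1$ say. There $t_1=2$, so $|w_1|s_0=3$, and \eqref{eq:tri} gives $\alpha_2+\alpha_3=1$. Since $|w_j|s_0=|1-t_j^2|\le\alpha_j(2+\alpha_j)$ and $\alpha_2,\alpha_3>0$, we get
\[
(|w_2|+|w_3|)s_0\le2+\alpha_2^2+\alpha_3^2<3=|w_1|s_0 .
\]
This contradicts the inequalities for the weights. So \eqref{eq:tri} holds up to $s=1$, where it gives the rest of \eqref{eq:ineq}.

Conversely, \eqref{eq:ineq} implies $|r_j|\le\frac12$. Hence $\alpha_j\le1$ and $\alpha_1+\alpha_2+\alpha_3\le2$ on $[0,1]$. Moreover,
\[
\frac d{ds}\log\frac{\alpha_j}{\alpha_i}=\frac1{2s}\Big(\frac1{t_j}-\frac1{t_i}\Big)
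\]
has the sign of $w_j-w_i$. If $w_i$ does not lie strictly between $w_j$ and $w_k$, then $(\alpha_j+\alpha_k)/\alpha_i$ is monotone. By \eqref{eq:ineq} it is at least one at both ends of the interval, and hence throughout. If $w_i$ lies strictly between them, then one of $w_j,w_k$ has the sign of $w_i$ and larger modulus, and the corresponding function $\alpha$ is at least $\alpha_i$. So \eqref{eq:tri} holds, and Theorem~\ref{thm:exist} applies.
\end{proof}

Now let $f$ be a proper CMC immersion of a sphere with three punctures such that each end is embedded. By \cite{kks} it is a trinoid with $m_j=1$ and $r_j>0$. By \cite{gks}, a triunduloid with necksizes $r_j$ exists whenever the first two conditions in \eqref{eq:ineq} hold. Theorems~\ref{thm:iso} and~\ref{thm:simple} therefore give:

\begin{cor}\label{cor:emb}
Every properly immersed CMC surface of genus zero with three ends, each of them embedded, is obtained from a triunduloid with the same necksizes by finitely many B\"acklund transforms. Any two triunduloids with the same necksizes are related in this way.
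\end{cor}

We call a trinoid \emph{symmetric} if reflection in some plane induces a symmetry of the immersion which maps each end to itself. Triunduloids are symmetric by Alexandrov reflection \cite{kks,gks}. Our final result decides when this remains true for immersed trinoids with embedded ends.

\begin{theorem}\label{thm:mirror}
Let $r_1,r_2,r_3\in(0,\frac12]$ satisfy \eqref{eq:ineq}. All trinoids with ends of types $(1,r_j)$ are symmetric if and only if there are no integers $n_1,n_2,n_3\ge2$ with odd sum such that
\begin{equation}\label{eq:res}
w_1:w_2:w_3=(n_1^2-1):(n_2^2-1):(n_3^2-1).
\end{equation}
\end{theorem}

\begin{proof}
We first show that $s$ and all $t_j$ are real at each zero of $\cD$. Suppose that $\cD(s)=0$ with $s$ not real, say $\Im s<0$. Choose $t_j=a_j+ib_j$ with $a_j,b_j>0$. By \eqref{eq:zeros} we may assume that $n=t_2+t_3-t_1$ is an integer, so that $b_1=b_2+b_3$. With $\gamma=\Re s/\Im s$, the equation $t_j^2=1-w_js$ gives
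\[
a_j=\gamma b_j+h(b_j),\qquad h(b)=\sqrt{1+(1+\gamma^2)b^2}.
\]
Hence $n=h(b_2)+h(b_3)-h(b_2+b_3)$. This is positive by the triangle inequality in the plane. It is less than $h(0)=1$ by the strict convexity of $h$. So $n$ is not an integer, a contradiction.

Thus $s$ is real. If $s\le1$, all $t_j$ are real. If $s>1$, each $t_j$ is either imaginary or real with $|t_j|<1$. By \eqref{eq:zeros} none of them can then be imaginary and non--zero. This proves the claim. It follows that case (iii) of Theorem~\ref{thm:class} occurs if and only if \eqref{eq:res} has a solution, with $n_j=|t_j(\mu)|$.

The map $X\mapsto-\bar X$ is a reflection of $\mathfrak{su}(2)$ in a plane. For a trinoid $f$ put $f^\dagger(z)=-\overline{f(\bar z)}$. Then $f$ is symmetric if and only if it is congruent to $f^\dagger$, and in this case we may position it so that $f=f^\dagger$. By \eqref{eq:family}, the map $(J\sigma)(z)=\overline{\sigma(\bar z)}$ then preserves the $d_\mu$--parallel sections for real $\mu$. By \eqref{eq:bt}, if $\hat f$ is the B\"acklund transform along $\ell$, then $\hat f^\dagger$ is the transform along $J\ell$. By Theorem~\ref{thm:iso}, $\hat f$ is symmetric if and only if $J\ell=\ell$.

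Suppose that \eqref{eq:res} has no solution. Scalar holonomy at $\mu$ would make each $c_j^2-1$ vanish to second order, which is case (iii). So the holonomy is not scalar, and distinct parallel line bundles have distinct holonomies. The holonomies $e^{\pm i\theta_j}$ of a parallel line bundle $\ell$ have modulus one. Since $J$ conjugates them and reverses the loops around the ends, $J\ell$ has the same holonomies as $\ell$. Thus $J\ell=\ell$, and every B\"acklund transform of a symmetric trinoid is symmetric. By Corollary~\ref{cor:emb} all trinoids with these ends are symmetric.

If \eqref{eq:res} has a solution, there is a trinoid $f$ with scalar holonomy at some real $\mu\in\D_*$. If $f$ is not symmetric we are done. Otherwise $J$ acts antiholomorphically on the $\C\mathbb P^1$ of parallel line bundles, and so it moves one of them. The B\"acklund transform along this line bundle is not symmetric.
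\end{proof}

\end{document}
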